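\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\newcommand{\M}{\mathfrak M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\bM}{\mathbf M}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bU}{\mathbf U}
\newcommand{\bE}{\mathbb E}
\newcommand{\SD}{\mathsf{SD}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{assumption}{Assumption}

\begin{document}

\title[Verlinde numbers and strange duality at all levels]{Verlinde numbers and strange duality on abelian surfaces at all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Euler characteristics of Theta bundles on the moduli spaces of semistable sheaves on an abelian surface, for every Mukai vector of positive square, primitive or not. The formulas are deduced from strange duality, which we prove in the same generality for a natural Bridgeland stability condition. For Gieseker stability, the duality holds when both vectors have divisibility at least three. In general, a nonzero duality map has rank equal to the Euler characteristic, but it need not be an isomorphism.
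\end{abstract}
\maketitle

\section{Introduction}

Fix a complex abelian surface $A$ and an ample class $H$. Marian and Oprea \cite{MO1} determined the Euler characteristics of the Theta bundles on the smooth moduli spaces of sheaves on $A$. They predicted that the symmetry of their formulas comes from a duality between spaces of sections. We treat both questions for Mukai vectors of arbitrary divisibility. The moduli spaces are then singular. They cannot be avoided, since the dual of the theta functions of level $k$ lives on a moduli space whose vector is divisible by $k$.

Let $\Lambda=\mathbb Z\oplus \mathrm{NS}(A)\oplus\mathbb Z$ be the algebraic Mukai lattice, so that $\chi(E,F)=-\langle v(E),v(F)\rangle$. It is even, of signature $(2,\rho(A))$. We write $v^2=\langle v,v\rangle=2d_v$. Let $\M_v$ be the moduli space of Gieseker $H$-semistable sheaves with vector $v$, with its reduced structure. It has three distinguished subvarieties. On $\mathsf M_v^+$ the determinant is fixed, on $\mathsf M_v^-$ the determinant of the Fourier--Mukai transform is fixed, and on $K_v$ both are fixed. We consider pairs $(v,w)$ subject to the following condition.

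\begin{assumption}\label{ass}
\begin{itemize}
\item[(i)] We have $d_v>0$, and $v$ has either positive rank, or rank zero and ample first Chern class.
\item[(ii)] We have $\chi(E'\otimes w)=0$ for every Jordan--H\"older factor $E'$ of a sheaf in $\M_v$.
\end{itemize}
\end{assumption}

Item (ii) says exactly that $\det R\Gamma(E\otimes^{\mathbf L} F)^{-1}$, for $F$ of class $w$, descends to a line bundle $\Theta_w$ on $\M_v$. When $H$ is generic, it reduces to $\chi(v\otimes w)=0$. Our first result extends Theorems 1, 2 and 3 of \cite{MO1}, with no condition on the divisibility of the vectors or on the Picard number, and without requiring $H$ to be generic.

\begin{theorem}\label{one}
Let $(v,w)$ satisfy Assumption \ref{ass}, and put $n=\binom{d_v+d_w-1}{d_v-1}$. Then
\begin{align*}
\chi(K_v,\Theta_w)&=d_v\,n, & \chi(\mathsf M_v^+,\Theta_w)&=\frac{c_1(v\otimes w)^2}{2d_v}\,n,\\
\chi(\M_v,\Theta_w)&=\frac{d_w^2}{d_v}\,n, & \chi(\mathsf M_v^-,\Theta_w)&=\frac{c_1(\hat v\otimes \hat w)^2}{2d_v}\,n,
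\end{align*}
where $\hat v$ and $\hat w$ are the cohomological Fourier--Mukai transforms.
\end{theorem}

Suppose now that $(v,w)$ and $(w,v)$ both satisfy Assumption \ref{ass}, and that $c_1(v\otimes w)\cdot H>0$. The determinant of $R\Gamma(E\otimes^{\mathbf L}F)$ then defines the strange duality morphisms of \cite{MO1},
$$\SD^\pm:H^0(\mathsf M_v^\pm,\Theta_w)^\vee\to H^0(\mathsf M_w^\pm,\Theta_v),\qquad
\SD:H^0(K_v,\Theta_w)^\vee\to H^0(\M_w,\Theta_v).$$
By Theorem \ref{one}, the two line bundles involved in each morphism have the same Euler characteristic. We call it the Verlinde number of the morphism.

\begin{theorem}\label{two}
In this situation, the following hold.
\begin{itemize}
\item[(i)] Either all three morphisms vanish, or each has rank equal to its Verlinde number.
\item[(ii)] If no isotropic vector of $\Lambda$ has pairing $1$ with $v$ or with $w$, the morphisms are nonzero. This applies whenever $v$ and $w$ are both non-primitive.
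\item[(iii)] If no isotropic vector of $\Lambda$ has pairing $1$ or $2$ with $v$ or with $w$, the morphisms are isomorphisms. This applies whenever each of $v$ and $w$ is divisible by an integer at least $3$.
\end{itemize}
\end{theorem}

Conjecture 1 of \cite{MO1} asserts that the morphisms are always zero or bijective. By (i), this is true when the Theta bundles have no higher cohomology. It is false in general, as an example in Subsection \ref{example} shows.

The exceptions disappear once stability is chosen to suit the two vectors. It is convenient to replace $F$ by its derived dual, and to work with $\RHom(F,E)$. So let $e,f\in\Lambda$ be any vectors with $e^2>0$, $f^2>0$ and $\langle e,f\rangle=0$. Above, $e=v$ and $f=w^\vee$. After changing the sign of $f$ if necessary,
\begin{equation}\label{Z0}
Z_0(a)=-\frac{\langle a,e\rangle}{e^2}+i\,\frac{\langle a,f\rangle}{f^2}
\end{equation}
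is the central charge of a Bridgeland stability condition $\sigma_0$.

\begin{theorem}\label{three}
On the moduli spaces of $\sigma_0$-semistable objects of classes $e$ and $f$, the Theta bundles have no higher cohomology, and $\SD^+$, $\SD^-$ and $\SD$ are isomorphisms.
\end{theorem}

Multiplying $e$ and $f$ by positive integers does not change the notion of $\sigma_0$-semistability. We obtain an analogue of level-rank duality on curves.

\begin{corollary}
For all $m,k\geq1$ we have
$$H^0(K_{\sigma_0}(me),\Theta_f^{\,k})^\vee\cong H^0(\M_{\sigma_0}(kf),\Theta_e^{\,m}).$$
In particular, every graded piece of the section ring of $\Theta_f$ on $K_{\sigma_0}(me)$ is spanned by determinantal theta functions.
\end{corollary}

The restriction to positive squares cannot be dropped. If $v=mu$ with $u$ primitive and isotropic, then $\M_v=\mathrm{Sym}^m\M_u$. In that case $\chi(\M_v,\Theta_w)=\binom{d_w+m-1}{m}$, whereas $\chi(K_w,\Theta_v)=d_w$.

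Besides the primitive case of \cite{MO1}, the first formula of Theorem \ref{one} is available for $v=2v_0$ with $v_0^2=2$, through the Riemann--Roch polynomial of O'Grady's sixfold \cite{R}. Its analogue for singular moduli spaces on $K3$ surfaces is due to Onorati and R\'ios Ortiz \cite{OR}. Strange duality on abelian surfaces was established in \cite{MO2} and \cite{BMOY} in three settings: in rank one, on products of elliptic curves in fiber degree one, and on generic surfaces when $c_1(v)=c_1(w)=H$ and the Euler characteristics are negative. In all of these the vectors are primitive.

Our proof starts from the idea of Belkale \cite{Be} and Marian--Oprea \cite{MO3} for curves: on a finite Quot scheme, the theta function pairs kernels with quotients diagonally. On an abelian surface the relevant Quot spaces are obstructed, and some kernels are unstable. We show that the diagonal property survives on the derived Quot space. The unstable kernels are handled by the quantization theorem of Halpern-Leistner \cite{HL2}, whose hypothesis follows here from the Hodge index theorem. The outcome is a reproducing formula for theta functions, which needs neither smoothness of the moduli spaces nor knowledge of the Verlinde numbers. We also use the Fourier--Mukai formulation of the duality due to Popa \cite{Po} and Oprea \cite{O}. The idea of leaving the Gieseker chamber to make the Theta bundles nef appears in \cite{BMOY}.

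\section{Preliminaries on moduli spaces and Theta bundles}

\subsection{Semistable objects}
Let $\Stab(A)$ be Bridgeland's connected space of stability conditions \cite[\S15]{Br}. The linear maps $Z:\Lambda_{\mathbb R}\to\mathbb C$ with negative definite kernel form two components, exchanged by conjugation. The central charge makes $\Stab(A)$ the universal cover of one of them.

Let $e^2>0$. The stack $\cM_\sigma(e)$ of $\sigma$-semistable objects of class $e$ and fixed phase has a proper good moduli space \cite[\S7]{AHLH}, whose reduction we denote by $\M_\sigma(e)$. Gieseker moduli spaces arise in this way at large volume \cite[\S14]{Br}, \cite{MYY}. We call $\sigma$ \emph{generic} for $e$ if all Jordan--H\"older factors of objects of $\cM_\sigma(e)$ have classes proportional to $e$. This holds outside a locally finite union of walls.

\begin{fact}\label{local}
Near a polystable object, $\cM_\sigma(e)$ and its good moduli space are \'etale locally $[\mu^{-1}(0)/G]$ and $\mu^{-1}(0)/\!/G$, where $\mu$ is the moment map of the Ext quiver \cite[Theorem 5.11]{D}. Hence $\M_\sigma(e)$ is normal, with rational singularities \cite[Theorem 1.1]{CB}, \cite[Theorem 1.2]{BS}. If the distinct stable summands of the object have classes $b_j$, then the fiber of the stack over it has dimension at most $d_e-\sum_j(d_{b_j}+1)$ \cite[Theorem 6.3]{CB}.
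\end{fact}

The next lemma records what we need about wall-crossing. The role of isotropic vectors in it is familiar from \cite{MYY} and \cite{Y2}.

\begin{lemma}\label{moduli}
Let $\sigma$ be arbitrary, and let $\tau$ be generic and close to $\sigma$.
\begin{itemize}
\item[(i)] The stack $\cM_\sigma(e)$ is a local complete intersection of pure dimension $e^2+1$.
\item[(ii)] The space $\M_\sigma(e)$ is irreducible, and is dominated by every component of the stack. The morphism $\M_\tau(e)\to\M_\sigma(e)$ is birational.
\item[(iii)] Stable objects are dense in $\cM_\sigma(e)$ if $\sigma$ is generic, or if no isotropic vector has pairing $1$ with $e$.
\item[(iv)] If no isotropic vector has pairing $1$ or $2$ with $e$, the complement of $\cM_\tau(e)$ in $\cM_\sigma(e)$ has codimension at least $2$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the objects whose Jordan--H\"older factors, listed with repetitions, have classes $e_1,\dots,e_k$. Set
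$$\delta=d_e+1-\sum_i(d_{e_i}+1)=\sum_{i<j}\langle e_i,e_j\rangle-(k-1).$$
Stable objects of class $b$ depend on $2d_b+2$ parameters, with $d_b\geq0$. By Fact \ref{local}, our objects form a locus of dimension at most $e^2+1-\delta$. The bound is strict where two factors are isomorphic.

The $e_i$ lie in one closed half of the positive cone of the hyperbolic space $\mathbb Re\oplus\ker Z$. Therefore
\begin{equation}\label{hodge}
\langle e_i,e_j\rangle\geq\sqrt{e_i^2e_j^2},
\end{equation}
with equality only for proportional classes. The graph joining $i\neq j$ when $\langle e_i,e_j\rangle>0$ is thus complete multipartite. It is connected because $e^2>0$, so $\delta\geq0$. Since $\mu$ takes values in the trace zero hyperplane, the expected dimension of the stack is $e^2+1$. This proves (i).

A general object of any component must have $\delta=0$ and distinct factors. If it is not stable, the graph is a star and the pairings along its edges equal $1$. By \eqref{hodge}, the factors are then
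\begin{equation}\label{star}
S,U_2,\dots,U_k,\qquad v(U_j)=u,\quad u^2=0,\quad\langle u,e\rangle=1.
\end{equation}
This gives (iii).

The fiber through a general object has dimension at most $-1$. So each component of the stack has image of the maximal dimension $e^2+2$, and dominates a component of $\M_\sigma(e)$. In particular this holds for the components of the open substack $\cM_\tau(e)$. Moreover, exactly one $\tau$-semistable object has the factors \eqref{star}. Indeed, $\Ext^1(U_i,U_j)=0$ for $i\neq j$, while $\Ext^1(S,U_j)$ and $\Ext^1(U_j,S)$ are lines. The object must be the extension between $S$ and $\bigoplus U_j$ with all components nonzero, in the direction prescribed by the $\tau$-phases. Hence $\M_\tau(e)\to\M_\sigma(e)$ is birational and bijective on components. The number of components is therefore independent of $\sigma$. For Gieseker stability and a generic polarization it equals one \cite{Y1}, \cite{PR}. We may apply this after shifting and twisting by a line bundle, and (ii) follows.

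For (iv), suppose $k\geq2$ and $\delta\leq1$, so that $\sum_i\langle e_i,e-e_i\rangle\leq2k$. An isotropic $e_i$ contributes at least $3$ to this sum, and any other $e_i$ contributes at least $k-1$. Two non-isotropic classes have pairing at least $2$. The only possibility is $k=2$, with $e_1=e_2$ of square $2$. Such objects remain $\tau$-semistable.
\end{proof}

For generic $\sigma$ the stack is consequently integral. Whenever stable objects exist, they form a smooth symplectic open subset of $\M_\sigma(e)$. Its complement is a union of even-dimensional strata, so it has codimension at least $2$.

\subsection{The Albanese map}
For families of objects we write
$$\Theta(F,E)=\det\RHom(F,E)^{-1}.$$
Fixing $F$ of class $f\in e^\perp$ gives a line bundle $\Theta_f$ on $\cM_\sigma(e)$, whose numerical class is linear in $f$. It descends to $\M_\sigma(e)$ when $f$ is orthogonal to all Jordan--H\"older factors.

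The two determinants define a map $\mathsf a:\M_\sigma(e)\to X_e=\widehat A\times A$. As before, we obtain the fiber $K_\sigma(e)$ and the subvarieties $\mathsf M^\pm_\sigma(e)$. The group $X=A\times\widehat A$ acts by translations and twists, and
$$\mathsf a(z\cdot E)=\mathsf a(E)+\Psi_e(z)$$
for an isogeny $\Psi_e$ of degree $d_e^4$ \cite{Y1}, \cite[\S6]{MO1}. This is an identity in $K$-theory, so it holds for all objects. It makes
$$q:K_\sigma(e)\times X\to\M_\sigma(e)$$
an \'etale cover of degree $d_e^4$. Thus $K_\sigma(e)$ has rational singularities, and by Lemma \ref{moduli} its birational type does not depend on $\sigma$. For a generic polarization it is a point or an irreducible symplectic variety \cite[Theorem 1.10]{PR}. Therefore $K_\sigma(e)$ is always irreducible, with $H^1(\cO)=0$. By the see-saw theorem,
$$q^*\Theta_f=\Theta_f\boxtimes\mathcal L$$
for a line bundle $\mathcal L$ on $X$.

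\begin{lemma}\label{ratios}
We have $\chi(\mathcal L)=d_e^2d_f^2$. With $v=e$ and $w=f^\vee$, the Euler characteristics of $\Theta_f$ on $\M_\sigma(e)$, $\mathsf M^+_\sigma(e)$ and $\mathsf M^-_\sigma(e)$ equal $\chi(K_\sigma(e),\Theta_f)$ multiplied respectively by
$$\frac{d_w^2}{d_v^2},\qquad\frac{c_1(v\otimes w)^2}{2d_v^2},\qquad\frac{c_1(\hat v\otimes\hat w)^2}{2d_v^2}.$$
\end{lemma}

\begin{proof}
By Grothendieck--Riemann--Roch, $c_1(\mathcal L)$ is bilinear in $(e,f)$. So $\chi(\mathcal L)$ is a polynomial function of $(e,f)$. Twisting both vectors by a line bundle changes $\mathcal L$ by an automorphism of $X$. The polynomial is therefore invariant under multiplication by $\exp\beta$, for every $\beta\in\mathrm{NS}(A)_{\mathbb R}$. If $e$ has nonzero rank, we may thus assume $c_1(e)=0$. This case is computed in \cite[\S6]{MO1} without using the Picard number, and the value is $d_e^2d_f^2$. Rank zero follows by continuity. Dividing by the degree of $q$ gives the first ratio.

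The other two ratios are those of \cite[\S\S4, 5]{MO1}. They come from the \'etale covers $K\times A\to\mathsf M^+$ and $K\times\widehat A\to\mathsf M^-$ of degree $d_e^4$, and from Grothendieck--Riemann--Roch along a single orbit. The only property of $K$ required there is $H^1(K,\cO)=0$.
\end{proof}

\subsection{Positivity}
Define $\xi_\sigma\in e^\perp_{\mathbb R}$ by $\langle\xi_\sigma,a\rangle=-\mathrm{Im}\,(Z(a)/Z(e))$. The real class $\Theta_{\xi_\sigma}$ descends to $\M_\sigma(e)$. It is nef by the Positivity Lemma of Bayer and Macr\`i \cite[Lemma 3.3]{BM}.

\begin{lemma}\label{big}
The class $\Theta_{\xi_\sigma}$ is big on $\M_\sigma(e)$ for every $\sigma$.
\end{lemma}

\begin{proof}
Call a chamber \emph{good} if some $\Theta_a$ is big on its moduli space. As $\tau$ ranges over a chamber, the $\xi_\tau$ fill an open cone of nef classes. In a good chamber they are therefore all big. A Gieseker chamber is good, by the GIT construction \cite[\S8.1]{HuL}. This also proves the lemma for primitive isotropic vectors, which have no walls.

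We use induction on $e^2$. It is enough to treat $\sigma$ in the closure of a good chamber. Indeed, Lemma \ref{moduli}(ii) then makes every chamber adjacent to $\sigma$ good, and $\Stab(A)$ is connected. If the general point of $\M_\sigma(e)$ is of type \eqref{star}, this space is finitely covered by $\M_\sigma(v(S))\times\M_\sigma(u)^{k-1}$, and induction applies.

Otherwise the general point is stable. Choose generic $\tau_\pm$ near $\sigma$, with $\tau_+$ in the good chamber, whose vectors satisfy $\xi_++\xi_-=2\xi_\sigma$. Let $p_\pm:W\to\M_{\tau_\pm}(e)$ be a common resolution. The two pullbacks of $\Theta_{\xi_-}$ are identified over the $\sigma$-stable locus. Their difference $p_+^*\Theta_{\xi_-}-p_-^*\Theta_{\xi_-}$ is thus represented by a divisor $\Delta$ which is exceptional over $\M_\sigma(e)$. On $W$ we have
$$2\,\Theta_{\xi_\sigma}\equiv p_+^*\Theta_{\xi_+}+p_-^*\Theta_{\xi_-}+\Delta.$$
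So $-\Delta$ is nef over $\M_\sigma(e)$, and $\Delta\geq0$ by the negativity lemma. The right side is a sum of a big class, a nef class and an effective class.
\end{proof}

\subsection{Adapted stability conditions}\label{adapted}
From now on, $e$, $f$ and $\sigma_0$ are as in Theorem \ref{three}. We write central charges as $Z=-x+iy$, and call $\sigma$ \emph{normalized} if $Z(e)=-1$ and $Z(f)=i$. We then take semistable objects $E$ of class $e$ to have phase $1$, and those $F$ of class $f$ to have phase $\frac12$.

By stability and Serre duality, $\RHom(F,E)$ lies in degrees $0$ and $1$. Its determinant is a section $\theta$ of $\Theta(F,E)$, vanishing exactly where $\Ext^1(F,E)\neq0$. The substitution $(E,F)\mapsto(F[1],E)$ transposes this complex and, after rotating $\sigma$, replaces $(e,f)$ by $(-f,e)$. We refer to it as \emph{symmetry}.

Every $a\in\Lambda$ decomposes as $a=x_0(a)e+y_0(a)f+\nu$, with $\nu$ in the negative definite space $\{e,f\}^\perp$. Put $|\nu|^2=-\nu^2$. If $\sigma_1$ is normalized, then $\ker Z_1$ is the graph of a linear map $T:\{e,f\}^\perp\to\mathbb Re+\mathbb Rf$. The kernel of
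\begin{equation}\label{segment}
Z_t=(1-t)Z_0+tZ_1,\qquad0\leq t\leq1,
\end{equation}
is the graph of $tT$, which is again negative definite. So \eqref{segment} lifts to a path $\sigma_t$. Its endpoint is $\sigma_0$ up to an even shift, which we ignore.

\begin{lemma}\label{index}
If $\sigma$ is normalized and close enough to $\sigma_0$, then every $a\in\Lambda$ with $0\leq x(a)\leq1$ and $0<y(a)<1$ satisfies $\langle a,e+f-a\rangle>0$.
\end{lemma}

\begin{proof}
We have
$$\langle a,e+f-a\rangle=x_0(1-x_0)\,e^2+y_0(1-y_0)\,f^2+|\nu|^2.$$
If $\nu=0$, then $(x_0,y_0)=(x,y)$ and the claim is clear. Otherwise $|\nu|$ is bounded below by a positive constant, since $\nu$ lies in a lattice. For $\sigma$ near $\sigma_0$, both $|x-x_0|$ and $|y-y_0|$ are at most $\epsilon|\nu|$. The expression is then at least $|\nu|^2-(e^2+f^2)\,\epsilon|\nu|(1+\epsilon|\nu|)$. For $\epsilon$ small, this is positive for all such $a$.
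\end{proof}

We say that $\sigma$ is \emph{adapted} if it is normalized, generic for $e$ and $f$, has rational central charge, and is so close to $\sigma_0$ that Lemmas \ref{moduli}(ii) and \ref{index} apply to both $(e,f)$ and $(-f,e)$. For adapted $\sigma$ we abbreviate $\M_e=\M_\sigma(e)$, and similarly for the other spaces.

Since $\xi_{\sigma_0}=f/f^2$, Lemma \ref{big} shows that $\Theta_f$ is big and nef on $\M_e$. Hence $\mathcal L$ is ample, and $\Theta_f$ is big and nef on $K_e$. Kawamata--Viehweg vanishing and the cover $q$ give
\begin{equation}\label{vanishing}
H^{>0}(\Theta_f)=0\quad\text{on }K_e,\ \mathsf M_e^\pm\text{ and }\M_e.
\end{equation}
By symmetry, the same holds for $\Theta_e$ on the spaces of class $f$. All these spaces map birationally to their counterparts for $\sigma_0$, which have rational singularities. It therefore suffices to prove Theorem \ref{three} for an adapted $\sigma$.

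\subsection{The three duality morphisms}
Let $\sigma$ be adapted. Since $H^1(\cO)=0$ on the Albanese fibers, we have
$$\Theta(F,E)=(\Theta_f\boxtimes\Theta_e)\otimes(\mathsf a\times\mathsf a)^*\mathcal P\quad\text{on }\M_e\times\M_f,$$
for a line bundle $\mathcal P$ on $X_e\times X_f$ which is trivial along both axes. Here $\Theta_f$ and $\Theta_e$ are defined by reference objects in $K_f$ and $K_e$.

Pull this identity back to a product of two $X$-orbits. As $\Theta(F,E)$ is invariant under the diagonal action, the associated homomorphisms satisfy $-\phi_{\mathcal L}=\widehat\Psi_e\circ\phi_{\mathcal P}\circ\Psi_f$. By Lemma \ref{ratios}, $\phi_{\mathcal P}$ has degree one. Thus $\mathcal P$ is a Poincar\'e bundle, and defines an equivalence $\Phi:\mathbf D(X_f)\to\mathbf D(X_e)$.

Consider the Verlinde bundles $\bE_e=\mathsf a_*\Theta_f$ and $\bE_f=\mathsf a_*\Theta_e$. We have $\Psi_e^*\bE_e=H^0(K_e,\Theta_f)\otimes\mathcal L$. Hence no twist of $\bE_e$ by $\mathrm{Pic}^0$ has higher cohomology, and likewise for $\bE_f$. The section $\theta$ gives a map of vector bundles
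$$\vartheta:\bE_e^\vee\to\Phi(\bE_f),$$
whose fibers are the morphisms $\SD$ for the various Albanese fibers of $\M_e$.

\begin{lemma}\label{equiv}
The map $\vartheta$ is an isomorphism if and only if its symmetric counterpart is. In that case $\SD^+$ and $\SD^-$ are isomorphisms too.
\end{lemma}

\begin{proof}
By Grothendieck duality, $\Phi^{-1}(\vartheta)$ is the dual of the symmetric counterpart of $\vartheta$. This gives the first claim.

Let $Y\subset X_e$ and $Y'\subset X_f$ be the abelian surfaces whose preimages are $\mathsf M_e^\pm$ and $\mathsf M_f^\pm$. The bundle $\mathcal P$ is trivial on $Y\times Y'$ by \cite[Lemma 1]{MO1}, whose $K$-theoretic proof applies to complexes. Therefore $Y'$ is the annihilator of $Y$, and $\mathcal P|_{Y\times X_f}$ pushes forward to $\cO_{Y'}[-2]$ on $X_f$. If $\vartheta$ is an isomorphism, we get
$$H^0(Y,\bE_e)^\vee=H^2(Y,\bE_e^\vee)\cong H^2(Y\times X_f,\mathcal P\otimes\bE_f)\cong H^0(Y',\bE_f).$$
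The last map is restriction to $Y\times Y'$, followed by $H^2(Y,\cO_Y)\cong\mathbb C$. The composite is thus contraction with $\theta|_{Y\times Y'}$, which is $\SD^\pm$.
\end{proof}

\section{Theta functions on Albanese fibers}

Throughout this section $\sigma$ is adapted, and $\mathcal A$ is its heart of objects with phases in $(0,1]$. The heart is noetherian, since $Z$ is rational. We will prove the following.

\begin{proposition}\label{span}
Assume that $d_f\geq2$, or that $\theta$ vanishes identically. Then, for every Albanese fiber $K_e$, the space $H^0(K_e,\Theta_f)$ is spanned by the sections $\theta(F,-)$ with $F\in\M_f$. Equivalently, $\vartheta$ is injective on every fiber.
\end{proposition}

The second hypothesis will only serve to reach a contradiction.

\subsection{Derived moduli stacks}
Boldface letters denote derived stacks. The stack $\cM_e$ is the truncation of an open substack $\bM_e$ of the derived stack of perfect complexes on $A$ \cite{TV}. Its tangent complex is $\RHom(E,E)[1]$, so it is quasi-smooth of virtual dimension $e^2$. Determinants of perfect complexes are defined on derived stacks, and are multiplicative in exact triangles \cite{STV}. We use Grothendieck duality in the following form; see \cite{GR}, \cite[\S6.4]{Lu} and \cite{HL2}.

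\begin{fact}\label{duality}
For a quasi-smooth morphism $\pi$, the complex $\omega_\pi=\pi^!\cO$ is a shifted line bundle, compatible with composition and base change. On the classical truncation it equals $\det(\mathbb L_\pi)[\operatorname{rank}\mathbb L_\pi]$. If $\pi$ is representable and proper, there is a trace $\int:\pi_*\omega_\pi\to\cO$, compatible with base change, which makes $\pi^!$ right adjoint to $\pi_*$.
\end{fact}

Note that $\Theta(E,E)$ is trivial on $\cM_e$. Indeed, the stabilizers of polystable objects act trivially on it, because $\chi$ is symmetric. So it descends to the normal space $\M_e$. On the stable locus it is trivialized by the symplectic form.

\begin{lemma}\label{lift}
Let $T$ be an affine scheme. Let $L$ be a line bundle on $T\times\bM_e$ whose restriction to $T\times\cM_e$ is the pullback of $\Theta_f$. Then restriction gives an isomorphism
$$H^0(T\times\bM_e,L)\cong\cO(T)\otimes H^0(\M_e,\Theta_f).$$
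The same holds with $e$ and $f$ exchanged.
\end{lemma}

\begin{proof}
By Lemma \ref{moduli}(i), $\bM_e$ is locally given by the Koszul complex of $r$ functions which generate a complete intersection ideal of codimension $r-1$. After a change of generators, one of the functions is zero. Hence $\mathcal H^{-1}(\cO_{\bM_e})$ is a line bundle on $\cM_e$, and the lower cohomology sheaves vanish.

The dual of this line bundle is a quotient of the obstruction sheaf $\mathcal Ext^2(E,E)$. So is $\cO_{\cM_e}$, by the Serre dual of the identity of $E$. The obstruction sheaf has generic rank one, and $\cM_e$ is integral, so the two quotients agree. We obtain an exact triangle $\Theta_f[1]\to L\to\Theta_f$, and conclude by \eqref{vanishing}.
\end{proof}

\subsection{Unstable objects}
Let $\bU$ be the derived stack of objects $F\in\mathcal A$ of class $f$ such that every nonzero subobject $S$ satisfies
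\begin{equation}\label{U}
x(S)\leq1,\qquad y(S)>0.
\end{equation}
These conditions bound the Harder--Narasimhan polygon. Thus $\bU$ is open in the stack of complexes, and is the union of $\bM_f$ and finitely many Harder--Narasimhan strata. It is quasi-smooth. The strata form a $\Theta$-stratification in the sense of Halpern-Leistner \cite[\S6]{HL1}, \cite[\S7]{AHLH}. Each carries the derived structure of the corresponding stack of filtered objects, and is quasi-smooth as well.

We need the following case of the quantization theorem \cite[Propositions 1.7.2 and 2.1.3]{HL2}. Weights are those of the canonical one-parameter subgroup at the associated graded object, normalized so that the normal complex $\mathbb N$ of a stratum has negative weights.

\begin{fact}\label{quant}
Let $j:\mathbf S\to\mathbf X$ be a closed $\Theta$-stratum in a quasi-smooth derived stack with affine diagonal, and let $L$ be a line bundle. Suppose that the weight of $j^!L$, which is that of $L\otimes\det\mathbb N$, is negative. Then $R\Gamma(\mathbf X,L)\cong R\Gamma(\mathbf X\setminus\mathbf S,L)$.
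\end{fact}

\begin{lemma}\label{extend}
Let $E_t$ be a family of objects of $\cM_e$ over a smooth affine scheme $T$. Then every section of $\Theta(F,E_t)$ over $T\times\bM_f$ extends uniquely to $T\times\bU$.
\end{lemma}

\begin{proof}
Consider an unstable stratum whose factors $F_1,\dots,F_k$ have classes $a_1,\dots,a_k$ and weights $n_1>\dots>n_k$. Put $s_m=a_1+\dots+a_m$. The normal complex is $\bigoplus_{i<j}\RHom(F_i,F_j)[1]$, and its $(i,j)$ summand has rank $\langle a_i,a_j\rangle$ and weight $n_j-n_i$. The line bundle $\Theta(F,E_t)$ has weight $-\sum n_i\langle a_i,e\rangle$. Summing by parts and using $\langle f,e\rangle=0$, we find the total weight
$$-\sum_{i<j}(n_i-n_j)\langle a_i,a_j\rangle-\sum_in_i\langle a_i,e\rangle
=-\sum_{m=1}^{k-1}(n_m-n_{m+1})\,\langle s_m,e+f-s_m\rangle.$$
All factors have phases in $(0,1)$, so $0<y(s_m)<1$. Each $s_m$ has phase greater than $\frac12$, so $0<x(s_m)\leq1$ by \eqref{U}. By Lemma \ref{index} the weight is negative. We now apply Fact \ref{quant} to the strata one at a time.
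\end{proof}

\subsection{A family of Quot spaces}
Fix Albanese fibers $K_e$ and $K_f$, and define $\Theta_f$ and $\Theta_e$ by reference objects in them. Let $K_e^s\subset K_e$ be the stable locus, and let $\mathcal K_f\subset\cM_f$ be the preimage of $K_f$.

\begin{lemma}\label{base}
Under the hypothesis of Proposition \ref{span}, there is an integral algebraic stack $B$ carrying a family of non-split extensions
$$0\to F_b\to G_b\to E_b\to0,\qquad E_b\in K_e^s,\quad F_b\in\mathcal K_f,$$
such that $B\to K_e^s$ is surjective and $H^0(B,\cO_B)=\mathbb C$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the classical stack of all such extensions. \'Etale locally on $K_e^s$, it is the projective scheme over $K_e^s\times\mathcal K_f$ of lines in $\Ext^1(E,F)$. The stack $\mathcal K_f$ has a proper good moduli space. Therefore $\rho:\mathcal B\to K_e^s$ is closed, and $\rho_*$ preserves coherence.

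The map $\rho$ is surjective, because each $\theta(-,E)$ has a zero on $K_f$. Indeed, if $d_f\geq2$, then $K_f$ has positive dimension and $\Theta_e$ is big on it. Let $B$ be a reduced irreducible component of $\mathcal B$ surjecting onto $K_e^s$.

A function on $B$ acts on the torsion-free coherent sheaf $\rho_*\cO_B$. The coefficients of its characteristic polynomial are regular on $K_e^s$. They are constant, since $K_e$ is normal and proper and $K_e\setminus K_e^s$ has codimension at least $2$. As $B$ is integral, the function is constant.
\end{proof}

The object $E_b$ is simple in $\mathcal A$, and subobjects of $F_b$ have $x\leq0$. Hence every subobject of $G_b$ has $x\leq1$. A nonzero subobject with $y=0$ would meet $F_b$ trivially and split the extension. Thus all nonzero subobjects of $G_b$ satisfy \eqref{U}. In particular,
\begin{equation}\label{nohom}
\Hom(E,G_b)=0\quad\text{for all }E\in\cM_e.
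\end{equation}

By \eqref{nohom} and Serre duality, $\RHom(G_b,E)$ has amplitude $[0,1]$. Let
$$\mathbf V=\operatorname{Spec}\operatorname{Sym}\bigl(\RHom(G_b,E)^\vee\bigr)\to B\times\bM_e$$
be the derived stack of maps $G_b\to E$. Let $\bQ\subset\mathbf V$ be the open locus of surjections in $\mathcal A$, with kernel $F$. Taking kernels defines a morphism $\bQ\to\bU$. The projection $\pi:\bQ\to B$ has a section $\iota$, given by the quotient $E_b$.

The relative tangent complex of $\pi$ is $\RHom(F,E)$. It has rank zero, and amplitude $[0,1]$ by \eqref{nohom}. So $\pi$ is quasi-smooth of virtual dimension zero. It is also representable and proper. To see this, note that any object of $\mathcal A$ of class $e$ has the maximal phase, hence is semistable. The truncation of $\bQ$ is therefore the whole relative Quot space of quotients of class $e$. It is of finite type by construction, and satisfies the valuative criteria by \cite[\S11]{BLM}.

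Let $\lambda$ be the pullback of $\Theta_f$ under $B\to K_e$, and let $L_2=\Theta(F,E_b)$ on $\bQ$.

\begin{lemma}\label{canonical}
We have $\omega_\pi\cong L_1\otimes L_2$, where $L_1$ is pulled back from a line bundle on $B\times\bM_e$ whose classical restriction is $\lambda^{-1}\boxtimes\Theta_f$.
\end{lemma}

\begin{proof}
The relative dualizing complex of $\mathbf V\to B\times\bM_e$ is equivariant for scaling. It is thus a graded invertible module over a nonnegatively graded algebra whose degree zero part is $\cO$. Such a module is induced from its lowest graded piece, so it is pulled back from the base. By Fact \ref{duality}, $\omega_\pi$ is then the pullback of a line bundle $N$ on $B\times\bM_e$. The classical restriction of $N$ is $\Theta(G_b,E)\otimes\Theta(E,E)^{-1}\cong\Theta(G_b,E)$.

On $\bQ$ we have $L_2=\Theta(G_b,E_b)\otimes\Theta(E,E_b)^{-1}$. So we may take
$$L_1=N\otimes\Theta(E,E_b)\otimes\Theta(G_b,E_b)^{-1}.$$
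Serre duality gives $\Theta(E,E_b)=\Theta(E_b,E)^{-1}$, and $\Theta(E_b,E_b)$ is trivial. The classical restriction of $L_1$ is therefore $\Theta(F_b,E)\otimes\Theta(F_b,E_b)^{-1}$. This equals $\lambda^{-1}\boxtimes\Theta_f$, since $\Theta(F,E)$ is an exterior product on $\M_e\times K_f$.
\end{proof}

\subsection{The reproducing formula}
For $F\in\bU$, the complex $\RHom(F,E_b)$ has rank zero and amplitude $[0,1]$. So $\theta(F,E_b)$ is a section of $L_2$ over $\bQ$. We show that it acts as a delta function at $\iota$. By Lemma \ref{canonical}, we may identify $\iota^*L_1$ with $\cO_B$.

\begin{lemma}\label{delta}
There is a constant $c\neq0$ such that, for every section $h$ of $L_1$ over the preimage of a smooth chart of $B$,
$$\int h\cdot\theta(F,E_b)=c\cdot\iota^*h.$$
\end{lemma}

\begin{proof}
The composition $F\to G_b\to E_b$ is a section $\varphi$ of $\RHom(F,E_b)$. Its derived zero locus parametrizes factorizations $G_b\to E\to E_b$. In such a factorization the second map is a surjection between objects of the same class, hence an isomorphism. So the derived zero locus is exactly $\iota:B\to\bQ$.

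Consider the universal situation. Let $\mathcal Y$ be the derived stack of pairs consisting of a perfect complex $C$ of rank zero and amplitude $[0,1]$, and a section of $C$. Let $\mathcal Z\subset\mathcal Y$ be the zero section. Smooth charts for these stacks are
$$Y_n=\{(M,s)\in\mathrm{Mat}_{n\times n}\times\mathbb C^n:Ms=0\},\qquad Z_n=\{s=0\}.$$
The scheme $Y_n$ is a complete intersection of dimension $n^2$, so $\mathcal Y$ is classical. By Cramer's rule, $\det M$ kills the ideal of $Z_n$. The determinant section therefore factors as $\cO_{\mathcal Y}\to\cO_{\mathcal Z}\to(\det C)^{-1}$. Moreover, multiplication by $\det M$ is an isomorphism
\begin{equation}\label{wiebe}
\cO_{Z_n}\cong R\mathcal Hom_{Y_n}(\cO_{Z_n},\cO_{Y_n}).
\end{equation}
In degree zero this is Wiebe's lemma on two regular sequences related by a square matrix \cite{W}. The higher terms vanish because $Y_n$ is Gorenstein and $Z_n$ is smooth of the same dimension.

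Pulling back by the map $\bQ\to\mathcal Y$ defined by $\varphi$, we factor $\theta$ as
$$\cO_{\bQ}\to\iota_*\cO_B\xrightarrow{\ \gamma\ }L_2.$$
Hence $\int h\theta=c\cdot\iota^*h$, where $c$ is the composite
$$\cO_B=\pi_*(L_1\otimes\iota_*\cO_B)\xrightarrow{\ \gamma\ }\pi_*\omega_\pi\to\cO_B.$$
It is a constant by Lemma \ref{base}. By duality on a derived fiber $\bQ_b$, it is nonzero if the restriction $\gamma_b$ is nonzero.

Near the point $\iota(b)$, lift $\bQ_b\to\mathcal Y$ to a map $\psi$ with values in some $Y_n$. The derived preimage of $Z_n$ is a reduced point, and a point maps quasi-smoothly to the smooth scheme $Z_n$. By base change for the cotangent complex, $\psi$ is quasi-smooth near $\iota(b)$. In particular it has finite Tor-amplitude, so $\psi^*$ commutes with the $R\mathcal Hom$ in \eqref{wiebe}. Thus $\gamma_b$ generates $\Hom(\cO_{\iota(b)},L_2|_{\bQ_b})\cong\mathbb C$.
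\end{proof}

\begin{proof}[Proof of Proposition \ref{span}]
Take $s\in H^0(\M_e,\Theta_f)$ and $t\in H^0(\M_f,\Theta_e)$. Work over an affine \'etale chart of $K_e^s$ which carries a universal object and a trivialization of $\Theta_f$, and over an affine chart of $B$ above it. By Lemmas \ref{lift} and \ref{canonical}, $s$ determines a section $\tilde s$ of $L_1\otimes\lambda$ on $\bQ$. By Lemmas \ref{lift} and \ref{extend}, $t$ lifts uniquely to $\bU$, and determines a section $\tilde t$ of $L_2\otimes\lambda^{-1}$ on $\bQ$. Since the lifts are unique, the local functions
$$\beta(s,t)=\int\tilde s\,\tilde t$$
glue to a function on $B$. By Lemma \ref{base}, it is a constant.

On $K_e\times\M_f$, write $\theta=\sum_ju_j\otimes t_j$, where the $t_j$ form a basis of $H^0(\M_f,\Theta_e)$. The $u_j$ span the same subspace $W\subset H^0(K_e,\Theta_f)$ as the sections $\theta(F,-)$. By uniqueness of lifts, $\theta(F,E_b)=\sum_ju_j(E_b)\,\tilde t_j$ on $\bQ$. Lemma \ref{delta} gives $\sum_j\beta(s,t_j)\,u_j(E_b)=c\,s(E_b)$. As $B$ surjects onto $K_e^s$, we conclude that
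$$s|_{K_e}=\frac1c\sum_j\beta(s,t_j)\,u_j\in W.$$

Now vary the fiber $K_f$. This leaves $W$ unchanged. Since $\mathcal P$ is a Poincar\'e bundle, it replaces $\bE_e$ by an arbitrary twist $\bE_e\otimes\alpha$ with $\alpha\in\mathrm{Pic}^0(X_e)$. None of these twists has higher cohomology. By continuous global generation \cite[Proposition 2.13]{PP}, their global sections together span each fiber of $\bE_e$. Therefore $W=H^0(K_e,\Theta_f)$.
\end{proof}

\section{Mukai vectors of arbitrary divisibility}

In this section we prove Theorems \ref{one} and \ref{three}. We first obtain the duality when $d_e,d_f\geq2$, then deduce the Euler characteristics, and finally return to the remaining cases.

\begin{lemma}\label{most}
If $\sigma$ is adapted and $d_e,d_f\geq2$, then $\vartheta$ is an isomorphism.
\end{lemma}

\begin{proof}
Apply Proposition \ref{span} and its symmetric form, together with Lemma \ref{ratios} and \eqref{vanishing}:
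$$h^0(K_e,\Theta_f)\leq h^0(\M_f,\Theta_e)=\frac{d_e^2}{d_f^2}\,h^0(K_f,\Theta_e)\leq\frac{d_e^2}{d_f^2}\,h^0(\M_e,\Theta_f)=h^0(K_e,\Theta_f).$$
So $\vartheta$ is a fiberwise injective map between bundles of equal rank.
\end{proof}

\begin{proposition}\label{verlinde}
Let $e^2>0$, and let $\tau$ be generic for $e$. For every $f\in e^\perp$,
$$\chi(K_\tau(e),\Theta_f)=d_e\binom{d_e+d_f-1}{d_e-1}.$$
\end{proposition}

\begin{proof}
If $d_e=1$, then $K_\tau(e)$ is a point. Suppose next that $e$ is primitive and $d_e\geq3$. Then $K_\tau(e)$ is a manifold of generalized Kummer type, and $\Theta_f$ has Beauville--Bogomolov square $f^2$ \cite[Proposition 5.16]{MYY}, \cite[\S1.4]{Y2}. The formula follows as in \cite[\S3]{MO1}.

Now let $e$ be arbitrary, with $d_e\geq2$. Both sides are polynomials in $f$. The vectors $\xi_{\tau'}$, for $\tau'$ in the chamber of $\tau$, fill an open cone of positive vectors in $e^\perp_{\mathbb R}$. This space has dimension at least $2$. The primitive vectors $f$ of the cone with $d_f\geq3$ are therefore Zariski dense, and it suffices to treat them.

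For such an $f$, the action of $\widetilde{GL}{}_2^+(\mathbb R)$ provides a normalized $\sigma_1$ in the chamber with $y_1=y_0$. The imaginary part is constant along \eqref{segment}, so the stable and semistable objects of phase $1$ do not change. Hence $\sigma_0$ lies in the same chamber, as does a nearby adapted $\sigma$. Lemmas \ref{most} and \ref{ratios}, and the known formula for the primitive vector $f$, give
$$\chi(K_\tau(e),\Theta_f)=\chi(\M_f,\Theta_e)=\frac{d_e^2}{d_f^2}\,d_f\binom{d_e+d_f-1}{d_f-1}=d_e\binom{d_e+d_f-1}{d_e-1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Write $\M_v=\M_\sigma(v)$ for a large volume $\sigma$, and choose a generic $\tau$ nearby. The map $K_\tau(v)\to K_v$ is birational, and both spaces have rational singularities. It therefore preserves $\chi(\Theta_w)$. The four formulas follow from Proposition \ref{verlinde} and Lemma \ref{ratios}.
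\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
We may replace $\sigma_0$ by an adapted $\sigma$. The vanishing is \eqref{vanishing}. By Lemmas \ref{equiv} and \ref{most} and by symmetry, it remains to show that $\vartheta$ is an isomorphism when $d_e=1$.

In that case $\vartheta$ is a map of line bundles, by Proposition \ref{verlinde} and Lemma \ref{ratios}. Suppose it vanishes at a point. The group $X$ acts transitively on $\M_e$, and its diagonal action preserves the zero locus of $\theta$. So $\theta$ vanishes identically. Proposition \ref{span} then applies, and says that $\vartheta$ is injective on every fiber. This is a contradiction.
\end{proof}

\section{Gieseker semistable sheaves}

\subsection{The rank of the duality morphisms}
To compare Gieseker stability with $\sigma_0$, we adapt Faltings' observation that an orthogonal object forces semistability \cite{F}.

\begin{lemma}\label{orth}
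Let $\sigma_1$ be normalized. Suppose that $E\in\cM_{\sigma_1}(e)$ and $F\in\cM_{\sigma_1}(f)$ satisfy $\RHom(F,E)=0$. Then $E$ and $F$ are semistable along the whole path \eqref{segment}.
\end{lemma}

\begin{proof}
Semistability is a closed condition on the stability parameter. Let $s$ be minimal such that both objects are semistable on $[s,1]$, and suppose $s>0$. For $t$ near $s$, the object $E$ is $\sigma_t$-semistable provided that $y_t(E')\geq0$ for all its $\sigma_s$-semistable subobjects $E'$ of phase $1$.

For such an $E'$, the complex $\RHom(F,E')$ lies in degrees $0$ and $1$, and $\Hom(F,E')\subset\Hom(F,E)=0$. Thus $\chi(F,E')\leq0$, which means $y_0(E')\geq0$. Since $y_s(E')=0$, we get $y_t(E')=(1-t/s)\,y_0(E')\geq0$ for $t<s$. So $E$ remains semistable slightly below $s$. By symmetry so does $F$, contradicting the choice of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
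Put $e=v$ and $f=w^\vee$. Since $c_1(v\otimes w)\cdot H>0$, there is a rational multiple $\beta$ of $H$ such that $v\exp(-\beta)$ and $w\exp(\beta)$ both have positive degree. For $m\gg0$, Gieseker semistability agrees with $\sigma_{\beta,mH}$-semistability for the vector $v$, and with $\sigma_{-\beta,mH}$-semistability for the vector $w$. Let $\phi,\phi'>0$ be the two phases. As $m$ grows, each tends to $0$ in positive rank and to $\frac12$ in rank zero. At least one rank is positive, so $\phi+\phi'<1$.

Derived duality takes $\sigma_{-\beta,mH}$-semistable objects of phase $\phi'$ to $\sigma_{\beta,mH}$-semistable objects of phase $-\phi'$ \cite{Ma}. We can therefore normalize $\sigma_{\beta,mH}$, and identify $\M_v$ and $\M_w$ with its moduli spaces of classes $e$ and $f$. Perturb it to a normalized $\sigma_1$ which is generic for both classes. By Lemma \ref{moduli}(ii) and normality, this changes neither the spaces of sections nor the duality morphisms.

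(i) If $\theta$ vanishes identically, so do the three morphisms. Otherwise, by Lemma \ref{orth}, the $X$-invariant open substack $\cM_{\sigma_1}(e)\cap\cM_{\sigma_0}(e)$ is nonempty. By Lemma \ref{moduli}(ii), it dominates both moduli spaces. By invariance, its image is also dense in their subvarieties $K$ and $\mathsf M^\pm$. The same holds for $f$. The rank of a section of an exterior product is unchanged by dominant pullback in each factor. So the three morphisms have the same ranks as for $\sigma_0$. By Theorem \ref{three} and Proposition \ref{verlinde}, these are the Verlinde numbers.

(ii) By Lemma \ref{moduli}(iii), stable objects are dense for every $\sigma_t$. Stability is open, the moduli spaces are irreducible, and the path is compact. Hence general objects of classes $e$ and $f$ are stable along the entire path. Since $\theta\neq0$ for $\sigma_0$, the same holds for $\sigma_1$.

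(iii) Apply Lemma \ref{moduli}(iv) finitely many times along the path. The moduli spaces for $\sigma_1$ and for an adapted $\sigma$ then parametrize the same objects, outside $X$-invariant subsets of codimension at least $2$. They are normal, so they have the same spaces of sections. We conclude by Theorem \ref{three}.
\end{proof}

\subsection{A nonzero morphism which is not an isomorphism}\label{example}
Let $A=C_1\times C_2$ be a product of non-isogenous elliptic curves, with any generic polarization. Let $h_i$ be the class of a fiber of the projection to $C_i$. For $k\geq1$, take
$$v=(1,0,-2),\qquad w=k\,(2,\,5h_1+2h_2,\,4).$$
Then $\mathsf M_v^+=A^{[2]}$. For $k=1$ all hypotheses of \cite[Conjecture 1]{MO1} hold. We claim that $\SD^+$ is neither zero nor bijective.

Let $V$ be a stable bundle of rank $2$ and degree $5$ on $C_1$, and let $N$ be a line bundle of degree $1$ on $C_2$. Restriction to the two fibrations shows that $V\boxtimes N$ is slope stable for every polarization. Let $Z\in A^{[2]}$ be general, with image $z_1+z_2$ in $C_1$. Then $H^0((V\boxtimes N)\otimes I_Z)\cong H^0(V(-z_1-z_2))$ is a line. The kernel $F_0$ of a general quotient of $V\boxtimes N$ of length one is stable, and $H^0(F_0\otimes I_Z)=0$. Since $F_0^{\oplus k}$ has vector $w$, we get $\SD^+\neq0$.

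Let $D\subset A^{[2]}$ be the prime divisor of subschemes contained in a fiber $C$ of class $h_1$. For any $F\in\mathsf M_w^+$, semistability gives $H^2(F(-C))=0$. So for general $Z\in D$,
$$h^0(F\otimes I_Z)\geq h^0(F(-C))\geq\chi(F(-C))=2k.$$
Hence every section in the image of the transpose of $\SD^+$ vanishes to order at least $2k$ along $D$.

On the other hand, write $\det F_0=P\otimes Q$, where $P$ is pulled back from a line bundle of degree $2$ on $C_1$, and $Q$ has class $3h_1+2h_2$. The determinant of a tautological class on $A^{[2]}$ depends only on the rank and determinant of the underlying class \cite{EGL}. Therefore
$$\Theta_w=\bigl(\det P^{[2]}\otimes\det Q^{[2]}\bigr)^k.$$
The wedge product of a basis of $H^0(P)$ is a section of $\det P^{[2]}$. Locally it has the form $\wp(z_1)-\wp(z_2)$, so it vanishes simply along $D$. The bundle $Q$ separates two general points of $C$, so $\det Q^{[2]}$ has a section which does not vanish along $D$. The $k$-th power of their product is a section of $\Theta_w$ of order exactly $k$ along $D$. Thus $\SD^+$ is not an isomorphism.

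\end{document}
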